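\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{cite}

\newcommand{\s}[1]{\textup{\textsf{#1}}}
\newcommand{\ZF}{\s{ZF}}
\newcommand{\AD}{\s{AD}}
\newcommand{\DC}{\s{DC}}
\newcommand{\DCR}{\ensuremath{\s{DC}_{\mathbb R}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Rr}{\langle \R,<\rangle}
\newcommand{\Can}{\mathcal{C}}
\newcommand{\Bai}{\mathcal{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\Gd}{\check\Gamma}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{fact}[thm]{Fact}
\newtheorem{q}{Question}
\theoremstyle{definition}
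\newtheorem{claim}[thm]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\begin{document}
\title{Infinite-Exponent Partition Relations\\from the Axiom of Determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The most basic infinite-exponent partition relation is $\omega\rightarrow(\omega)^\omega$. It follows from several strengthenings of the Axiom of Determinacy \AD, but whether it follows from \AD\ itself is a long-standing open problem, even over $\ZF+\DC$.

We prove in $\ZF+\DCR$ that it does, and we determine exactly which infinite-exponent partition relations hold on the real line under \AD\ (Theorem \ref{ramsey:thm}). These results come from the solution of a second open problem: over the same base theory, \AD\ implies that every set of reals is $\infty$-Borel (Theorem \ref{borel:thm}).

\section{Introduction}\label{intro:section}
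\subsection{Background and main results}
Mathias \cite{mathias} showed that $\omega\rightarrow(\omega)^\omega$ holds in Solovay's model. Lebesgue measurability, the Baire property and the perfect set property hold there for all sets of reals, and each of these also follows from \AD, so it is natural to ask the same of the partition relation. Prikry \cite{prikry} derived it from $\AD_\R$, the determinacy of games with real moves. Harrington and Kechris \cite{harringtonkechris} proved it for projective colourings from Projective Determinacy, and Martin and Steel \cite{martinsteel} proved it from $\AD+V=L(\R)$. The question for \AD\ is recorded in \cite[\S27]{kanamori} and \cite[Problem 2.4]{miller}, and explicitly over $\ZF+\DC$ in \cite{ikegami}.

Under \AD, Mathias's argument applies to every colouring which is \emph{$\infty$-Borel}. That all sets of reals are $\infty$-Borel is one of the three clauses which Woodin added to \AD\ to form $\AD^+$, the others being \DCR\ and ordinal determinacy. It was not known whether this clause follows from \AD\ and \DCR; see \cite{larson} for an account of the subject.

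Recently, Gardiner \cite{gardiner} classified the infinite-exponent partition relations on the real line in Solovay's model and, using an observation of Chan, under $\AD^+$ and $\AD_\R$. We show that \AD\ suffices. Our two main results are as follows.

\begin{thm}\label{ramsey:thm}
$(\ZF+\DCR+\AD)$ The relation $\omega\rightarrow(\omega)^\omega$ holds. Moreover, for infinite order types $\tau\le\sigma$, we have $\Rr\rightarrow(\sigma)^\tau$ if and only if $(\sigma,\tau)$ or $(\sigma^*,\tau^*)$ is one of the following:
\begin{enumerate}[(a)]
\item $(\omega+n,\ \omega+k)$, where $k\le n<\omega$;
\item $(\omega+\alpha^*,\ \omega)$, where $\alpha$ is a countable ordinal;
\item $(\omega+\psi,\ \omega+1)$, where $\psi\ne0$ is a countable order type and $\omega+1\not\le\psi$.
\end{enumerate}
\end{thm}

\begin{thm}\label{borel:thm}
$(\ZF+\DCR+\AD)$ Every set of reals is $\infty$-Borel.
\end{thm}

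In the rest of this section we fix notation, list the consequences of determinacy that we need, and describe the idea of the proof. In \S\ref{codes:section} we show how certain parameters can be removed from the definition of an $\infty$-Borel code. The main new argument is in \S\ref{selfcoding:section}, which deals with well-ordered unions. We prove Theorem \ref{borel:thm} in \S\ref{wadge:section} and deduce Theorem \ref{ramsey:thm} in \S\ref{partition:section}. The proofs use basic forcing and classical facts about \AD. They use no scales and no fine structure.

\subsection{Terminology and notation}
For order types, $\tau\le\sigma$ means that $\tau$ embeds in $\sigma$, and $\sigma^*$ is the reverse of $\sigma$. If $L$ is a linear order, $[L]^\tau$ is the set of its subsets of type $\tau$. The relation $L\rightarrow(\sigma)^\tau$ says that every $F:[L]^\tau\to2$ is constant on $[H]^\tau$ for some $H\in[L]^\sigma$.

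By a \emph{real} we mean an element of $\Can={}^\omega2$. We regard $\Bai={}^\omega\omega$, $[\omega]^\omega$ and $\R$ as Borel subsets of $\Can$ in the standard ways, and we identify finite powers of $\Can$ or $\Bai$ with the space itself. For a relation $R$, write $R_x=\{u:(x,u)\in R\}$. The set of reals coding well-orders is $\WO$, and $|t|$ is the order type coded by $t\in\WO$. For a countable ordinal $\xi>0$, the Polish space ${}^\omega\xi$ has basic open sets $N_s=\{h:s\subseteq h\}$ for $s\in{}^{<\omega}\xi$. The surjections form a comeagre subset of it.

The letters $d,e$ denote Turing degrees, and a \emph{cone} is a set of the form $\{d:d\ge_Td_0\}$. A set of reals is \emph{cofinal} if every real is recursive in one of its members.

\begin{defn}
A \emph{code} is a triple $c=(S,\gamma,\varphi)$, where $\gamma$ is an ordinal, $S\subseteq\gamma$, and $\varphi$ is a sentence in the language of set theory with two unary predicates. It codes the set
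\[B_c\coloneqq\{x\in\Can:\langle L_\gamma[S,x],\in,S,x\rangle\models\varphi\}.\]
A set of reals is \emph{$\infty$-Borel} if it equals $B_c$ for some code $c$.
\end{defn}

This agrees with the definition by infinitary Borel codes; see \cite{larson}. We treat each code as a set of ordinals, by some fixed absolute coding. The statement $x\in B_c$ is absolute to inner models containing $c$ and $x$. By reflection, if $S$ is a set of ordinals then any set of the form $\{x:L[S,x]\models\varphi(S,x)\}$ has a code definable from $S$.

\subsection{A note on Choice and Determinacy}
The principle \DCR\ is Dependent Choice for relations on the reals. Assume $\DCR+\AD$ and let $A_0$ be a set of reals. Then $L(A_0,\R)$ satisfies $\DC+\AD$, and in it every set is ordinal definable from $A_0$ and a real. A code for $A_0$ in this model is a code for $A_0$ in $V$. It is therefore enough to prove Theorem \ref{borel:thm} under the following hypothesis, which \emph{we assume until the end of \S\ref{wadge:section}}:
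\begin{equation}\tag{$\star$}\label{star}
\begin{gathered}
\ZF+\DC+\AD\text{ holds, and $A_0$ is a set such that}\\
\text{every set is ordinal definable from $A_0$ and a real.}
\end{gathered}
\end{equation}

A set is $\OD(p)$ if it is definable from $A_0$, $p$ and ordinals, and is $\OD$ if no $p$ is needed. The parameter $p$ may be any set, in particular a finite tuple. We stress that the \emph{members} of $p$ are not allowed as parameters: a Turing degree $d$ need not have an $\OD(d)$ member. The class $\OD(p)$ has a well-order which is uniformly definable from $p$ and $A_0$, and ``least" refers to this order. The hereditarily $\OD(p)$ sets form an inner model $\HOD(p)$ of \s{ZFC}. For an infinite ordinal $\xi$, put
\[\xi^+(p)\coloneqq(\xi^+)^{\HOD(p)},\qquad \omega_1(p)\coloneqq\omega^+(p).\]
So $\xi^+(p)$ is the least non-zero ordinal onto which there is no $\OD(p)$ surjection from $\xi$.

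The following consequences of $\DC+\AD$ are classical \cite{kanamori,larson,martin}.

\begin{fact}\label{ad:fact}\leavevmode
\begin{enumerate}[(a)]
\item In a Polish space, every set has the Baire property, and every well-ordered union of meagre sets is meagre.
\item Every well-orderable family of subsets of a countable set is countable.
\item Every set of Turing degrees contains a cone or is disjoint from a cone. The cones thus generate a countably complete ultrafilter $\mu$.
\end{enumerate}
\end{fact}

By (b), a countable set has only countably many $\OD(p)$ subsets, and $\xi^+(p)$ is countable when $\xi$ is. We also need the following form of Martin's theorem.

\begin{lemma}[Martin]\label{martin:lemma}
Every cofinal set $Y\subseteq\Can$ has a cofinal closed subset.
\end{lemma}
\begin{proof}
Let player I produce $a\in\Can$, while player II produces $i\in\omega$ followed by $x\in\Can$. Player II wins if $x\in Y$ and the $i$th machine with oracle $x$ computes $a$. Given a strategy for I, pick $x\in Y$ computing it. By the recursion theorem there is $i$ such that the $i$th machine with oracle $x$ computes the strategy's reply to $(i,x)$. So I has no winning strategy, and hence II has one. The reals $x$ which it produces form a compact cofinal subset of $Y$.
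\end{proof}

\subsection{Motivation}
One would like to prove Theorem \ref{borel:thm} by induction along the Wadge hierarchy. Real quantifiers preserve $\infty$-Borelness, by a theorem of Woodin. The difficulty lies with well-ordered unions. If each $X_\alpha$ has a code, then to obtain a code for $\bigcup_\alpha X_\alpha$ we must \emph{choose} codes for the $X_\alpha$.

It would suffice to find a single real $y$ such that every $X_\alpha$ has an $\OD(y)$ code. If there is none, then each $y$ determines the first set $X(y)$ in the sequence which has no $\OD(y)$ code. We find a Turing-invariant property of the pair $(X(y),y)$ which we can make true by increasing $y$, and then false by increasing $y$ again, without changing $X(y)$. This contradicts Fact \ref{ad:fact}(c). The property says that $X(y)$ picks out countably many points of a closed set recursive in $y$, and that one of these points collapses $\omega_1(y)$. We make it true by adding a generic closed set, and false by a generic collapse.

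\section{Codes and their parameters}\label{codes:section}
The use of ultraproducts by $\mu$ and of Vop\v{e}nka algebras to produce codes is due to Woodin; see \cite{caicedoketchersid,larson}. Our use of Baire category is in the spirit of the generic codes of Kechris and Woodin \cite{kechriswoodin}. We give full proofs, since we need to keep exact track of parameters.

\begin{defn}
A set of reals is \emph{$p$-coded} if it has an $\OD(p)$ code.
\end{defn}

By \eqref{star}, a set is $\infty$-Borel if and only if it is $z$-coded for some real $z$.

\begin{obs}\label{closure:obs}\leavevmode
\begin{enumerate}[(a)]
\item If $p$ is $\OD(q)$, then every $p$-coded set is $q$-coded.
\item The $p$-coded sets form a Boolean algebra. If $\langle c_\alpha:\alpha<\theta\rangle$ is any sequence of codes, then $\bigcup_\alpha B_{c_\alpha}$ is $\infty$-Borel. By \DC, a countable union of $\infty$-Borel sets is therefore $\infty$-Borel.
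\item Every $\Sigma^1_1(w)$ set is $w$-coded.
\item If $B$ is $p$-coded and the real $w$ describes a continuous map $f$, then $f^{-1}[B]$ is $(p,w)$-coded. In particular, if $R$ is $p$-coded then $R_w$ is $(p,w)$-coded.
\end{enumerate}
\end{obs}
\begin{proof}
Part (a) is trivial. In the other parts, combine the given codes and reals into one set of ordinals $S$. Membership of $x$ in the new set is then computed correctly in $L[S,x]$; for (c) this is Mostowski absoluteness.
\end{proof}

The next two lemmas remove a Turing degree from a list of parameters.

\begin{lemma}\label{cone:lemma}
Let $d\mapsto B^d$ be an $\OD(p)$ map such that $B^d$ is a $(p,d)$-coded set of reals for a cone of $d$. Then
\[\lim\nolimits_dB^d\coloneqq\{x:x\in B^d\text{ for a cone of }d\}\]
is $p$-coded.
\end{lemma}
\begin{proof}
Let $c_d$ be the least $\OD(p,d)$ code for $B^d$, whenever there is one. For a real $x$, form the ultraproduct $\prod_dL[c_d,x]/\mu$. \L o\'s's theorem holds because the factors have canonical well-orders. The ultraproduct is well-founded by \DC\ and countable completeness, so we identify it with its transitive collapse. The constant function with value $x$ represents $x$. The function $d\mapsto c_d$ represents a code $c$, which is a set of ordinals determined by the ultrapower of the ordinals alone. So $c$ is $\OD(p)$ and does not depend on $x$. By \L o\'s's theorem and absoluteness, $x\in B_c$ if and only if $x\in B^d$ for a cone of $d$.
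\end{proof}

\begin{lemma}\label{stable:lemma}
Let $I$ be a countable $\OD(p)$ set. For a cone of $e$, every $\OD(p,e)$ subset of $I$ is $\OD(p)$.
\end{lemma}
\begin{proof}
List the $\OD(p,e)$ subsets of $I$ in their canonical order as $\langle a^e_\beta:\beta<\theta_e\rangle$. If $\beta<\theta_e$ for a cone of $e$, then by countable completeness $a^e_\beta$ has a constant value $a_\beta$ on a cone. The sets $a_\beta$ are $\OD(p)$ and distinct, so the least $\theta$ for which $a_\theta$ is undefined is countable. Intersecting countably many cones, we find a cone on which $\theta_e=\theta$ and $a^e_\beta=a_\beta$ for all $\beta<\theta$.
\end{proof}

We can also remove a generic enumeration of a countable ordinal.

\begin{lemma}\label{category:lemma}
Let $\xi$ be a countably infinite ordinal.
\begin{enumerate}[(a)]
\item If $B$ is $\OD(p)$, and is $(p,h)$-coded for a non-meagre set of $h\in{}^\omega\xi$, then $B$ is $p$-coded.
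\item For comeagre many $h\in{}^\omega\xi$ we have $\omega_1(p,h)=\xi^+(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $c_h$ be the least $\OD(p,h)$ code for $B$, whenever there is one. The map $h\mapsto c_h$ is $\OD(p)$, and its domain is comeagre in some $N_{s_0}$. Define an $\OD(p)$ name for the forcing ${}^{<\omega}\xi$ by
\[\dot c\coloneqq\{(\check\beta,s):s\supseteq s_0\text{ and }\beta\in c_h\text{ for comeagre many }h\in N_s\}.\]
For each ordinal $\beta$, the Baire property shows that $\beta\in c_h\iff\beta\in\dot c^{\,h}$ for comeagre many $h\in N_{s_0}$. As well-ordered unions of meagre sets are meagre, $c_h=\dot c^{\,h}$ for comeagre many $h\in N_{s_0}$.

Let $S$ be an $\OD(p)$ set of ordinals coding $\xi$, $s_0$ and $\dot c$, and let $x$ be any real. By Fact \ref{ad:fact}(b), comeagre many $h$ are generic over $L[S,x]$. So every $s\supseteq s_0$ extends to a generic $h$ for which $\dot c^{\,h}$ is a code for $B$. It follows that
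\[x\in B\iff L[S,x]\models\text{``}s_0\Vdash\check x\in B_{\dot c}\text{''},\]
and so $B$ is $p$-coded.

(b) Put $\zeta=\xi^+(p)$. If $h$ is surjective then $\omega_1(p,h)\ge\zeta$. Suppose that for a non-meagre set of $h$ there is an $\OD(p,h)$ surjection $\omega\to\zeta$, and let $f_h$ be the least one. Put $F(s,n)=\beta$ if $f_h(n)=\beta$ for comeagre many $h\in N_s$. For each $\beta<\zeta$ there is $n$ such that $\{h:f_h(n)=\beta\}$ is non-meagre. So $F$ is an $\OD(p)$ partial map from ${}^{<\omega}\xi\times\omega$ onto $\zeta$, which is impossible.
\end{proof}

We now introduce the Vop\v{e}nka algebra of a countable set. Let $I\subseteq\Can$ be non-empty, countable and $\OD(p)$. Write $\BB=\BB(I,p)$ for the Boolean algebra of $\OD(p)$ subsets of $I$, and $\BB^+$ for $\BB\setminus\{\emptyset\}$. The algebra is countable, so its space of ultrafilters $\Omega=\Omega(I,p)$ is compact and metrisable. The clopen subsets of $\Omega$ are the sets $N_b=\{G:b\in G\}$ for $b\in\BB$. Define a continuous map $\pi:\Omega\to\Can$ by
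\[\pi(G)(n)=1\iff\{x\in I:x(n)=1\}\in G.\]
Each $x\in I$ gives a point $\hat x\coloneqq\{b\in\BB:x\in b\}$ of $\Omega$, and $\pi(\hat x)=x$.

When $p$ is $\OD(q)$, call $G\in\Omega$ \emph{$q$-generic} if it meets every $\OD(q)$ dense subset of $\BB^+$. There are countably many such subsets, so the $q$-generic points form a dense $G_\delta$ set.

\begin{lemma}\label{vopenka:lemma}\leavevmode
\begin{enumerate}[(a)]
\item Suppose that $p$ is $\OD(q)$, $B$ is $q$-coded, $G$ is $q$-generic and $\pi(G)\in B$. Then there is $b\in G$ such that $\pi(G')\in B$ for every $q$-generic $G'\in N_b$.
\item If $B\supseteq I$ is $p$-coded, then $\pi(G)\in B$ for every $p$-generic $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The canonical well-order of $\BB$ gives a copy of $\BB$ in $\HOD(q)$, together with a name for $\pi(G)$. The $q$-generic points correspond to the $\HOD(q)$-generic filters on this copy, and $\HOD(q)$ contains a code $c$ for $B$. Take $b\in G$ forcing that $\pi(G)\in B_c$.

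(b) If $D\subseteq\BB^+$ is dense and $\OD(p)$, then $I\setminus\bigcup D$ is an element of $\BB$ with no subset in $D$, so it is empty. Hence $\hat x$ is $p$-generic for every $x\in I$. Now suppose that $G$ is $p$-generic and $\pi(G)\notin B$. Apply (a) to the complement of $B$ to get $b\in G$, and pick $x\in b$. Then $x=\pi(\hat x)\notin B$, contradicting $I\subseteq B$.
\end{proof}

\begin{cor}\label{countable:cor}
Every member of a countable $p$-coded set is $\OD(p)$.
\end{cor}
\begin{proof}
Let $B$ be countable and $p$-coded, and suppose that the $\OD(p)$ set $I=\{x\in B:x\text{ is not }\OD(p)\}$ is non-empty. No element of $\BB(I,p)$ is a singleton, so $\pi$ is not constant on any non-empty $N_b$. Its fibres are thus nowhere dense, and $\pi^{-1}[B]$ is meagre. This contradicts Lemma \ref{vopenka:lemma}(b).
\end{proof}

Fix a $\Sigma^1_1$ set $\mathcal U\subseteq\Can\times\Can$ such that, for every real $a$, each $\Sigma^1_1(a)$ set equals $\mathcal U_w$ for some $w\le_Ta$.

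\begin{lemma}\label{cover:lemma}
Let $D$ be $p$-coded. There is an $\OD(p)$ map $d\mapsto D^d$ such that for each $d$:
\begin{enumerate}[(a)]
\item $\{x\in D:x\le_Td\}\subseteq D^d\subseteq D$;
\item there is a countably infinite ordinal $\xi$ such that, for every surjection $h:\omega\to\xi$, we have $D^d=\mathcal U_w$ for some $\OD(p,d,h)$ real $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I=\{x\in D:x\le_Td\}$. If $I$ is empty, put $D^d=\emptyset$. Otherwise put $q=(p,d)$ and
\[D^d\coloneqq\{\pi(G):G\in\Omega(I,q)\text{ is $q$-generic}\}.\]
Part (a) follows from Lemma \ref{vopenka:lemma}(b) and the fact that each $\hat x$ is $q$-generic. For (b), choose $\xi$ with $\OD(q)$ surjections onto $\BB(I,q)$ and onto the family of $\OD(q)$ dense sets. Composing with $h$ enumerates both in type $\omega$. There is then an $\OD(q,h)$ real $a$ which describes the algebra, the dense sets, and the elements $\{x\in I:x(n)=1\}$. The set $D^d$ is $\Sigma^1_1(a)$.
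\end{proof}

\begin{cor}[Woodin]\label{projection:cor}
The projection of an $\infty$-Borel subset of $\Can\times\Can$ is $\infty$-Borel.
\end{cor}
\begin{proof}
Let $D$ be $p$-coded, and let $B^d$ be the projection of $D^d$. With $\xi$ as in Lemma \ref{cover:lemma}(b), the $\OD(p,d)$ set $B^d$ is $(p,d,h)$-coded for every surjection $h:\omega\to\xi$, by Observation \ref{closure:obs}(c). So it is $(p,d)$-coded by Lemma \ref{category:lemma}(a). The projection of $D$ is $\lim_dB^d$, and Lemma \ref{cone:lemma} applies.
\end{proof}

The last two results of this section let us pass from analytic pieces of a set to the whole set.

\begin{lemma}\label{uniform:lemma}
Let $W\subseteq\Can$ and $R\subseteq W\times\Can$. Suppose that $R\cap(K\times\Can)$ is $\infty$-Borel for every analytic $K\subseteq W$. Then there is a real $z$ such that $R_w$ is $(z,w)$-coded for every $w\in W$.
\end{lemma}
\begin{proof}
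If not, then
\[Y\coloneqq\{z\oplus w:w\in W\text{ and $R_w$ is not $(z,w)$-coded}\}\]
is cofinal. Let $Y'\subseteq Y$ be closed and cofinal, by Lemma \ref{martin:lemma}. The set $K=\{w:\exists z\ (z\oplus w\in Y')\}$ is an analytic subset of $W$, so $R\cap(K\times\Can)$ is $a$-coded for some real $a$. Take $z\oplus w\in Y'$ computing $a$. Then $R_w$ is $(a,w)$-coded, hence $(z,w)$-coded, contradicting $z\oplus w\in Y$.
\end{proof}

\begin{prop}\label{gluing:prop}
Let $A\subseteq D\subseteq\Can$, where $D$ is $\infty$-Borel. If $A\cap K$ is $\infty$-Borel for every analytic $K\subseteq D$, then $A$ is $\infty$-Borel.
\end{prop}
\begin{proof}
Let $W=\{w:\mathcal U_w\subseteq D\}$ and $R=\{(w,u):w\in W,\ u\in A\cap\mathcal U_w\}$. If $K\subseteq W$ is analytic, then $K'=\bigcup_{w\in K}\mathcal U_w$ is an analytic subset of $D$, and
\[R\cap(K\times\Can)=\mathcal U\cap\big(K\times(A\cap K')\big)\]
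is $\infty$-Borel. By Lemma \ref{uniform:lemma} there is a real $z$ such that $A\cap\mathcal U_w$ is $(z,w)$-coded for all $w\in W$. Increasing $z$, we may assume that $A$ is $\OD(z)$ and $D$ is $z$-coded.

Apply Lemma \ref{cover:lemma} with $p=z$. Given $d$, take $\xi$ as in part (b) of that lemma. The $\OD(z,d)$ set $A\cap D^d$ is $(z,d,h)$-coded for every surjection $h:\omega\to\xi$, so it is $(z,d)$-coded by Lemma \ref{category:lemma}(a). Hence $A=\lim_d(A\cap D^d)$ is $z$-coded.
\end{proof}

\section{Self-coding sets}\label{selfcoding:section}
The well-ordered unions which arise in \S\ref{wadge:section} are unions of sets of the following kind.

\begin{defn}
A non-empty set $X\subseteq\Can$ is \emph{self-coding} if $X$ is $\OD$ and $X$ is $x$-coded for every $x\in X$.
\end{defn}

The aim of this section is to show that one real suffices for all such sets.

\begin{prop}\label{selfcoding:prop}
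There is a real $y$ such that every self-coding set is $y$-coded. Consequently, the union of any family of self-coding sets is $\infty$-Borel.
\end{prop}

Here is the property which we shall make first true and then false.

\begin{defn}\label{hide:defn}
A real $y$ \emph{hides a collapse over} $X\subseteq\Can$ if there is a closed set $P\subseteq\Can\times\Can$, given by a tree recursive in $y$, such that
\begin{enumerate}[(i)]
\item $P\cap(X\times\Can)$ is countable, and
\item $P\cap(X\times\Can)$ contains a pair $(x,t)$ with $t\in\WO$ and $|t|\ge\omega_1(y)$.
\end{enumerate}
\end{defn}

This depends only on $X$ and the Turing degree of $y$.

\begin{obs}\label{hide:obs}
If $y$ hides a collapse over $X$, then $X$ is not $y$-coded.
\end{obs}
\begin{proof}
Otherwise $P\cap(X\times\Can)$ is a countable $y$-coded set. By Corollary \ref{countable:cor}, the real $t$ in (ii) is $\OD(y)$, and so $|t|<\omega_1(y)$.
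\end{proof}

The next lemma is the heart of the paper. It is a statement of Posner--Robinson type \cite{posnerrobinson}. Like Kumabe--Slaman forcing \cite{shoreslaman}, the forcing in its proof has conditions which mention finitely many reals that cannot be recovered from the generic object. Countable definable sets of reals without definable members were obtained in a different way by Kanovei and Lyubetsky \cite{kanoveilyubetsky}.

\begin{lemma}\label{on:lemma}
Suppose that $X$ is self-coding and is not $y_0$-coded, where $y_0$ is a real. Then some $y_1\ge_Ty_0$ hides a collapse over $X$.
\end{lemma}
\begin{proof}
By Lemma \ref{cone:lemma}, the set of $d$ such that $X$ is $(y_0,d)$-coded contains no cone. We may therefore fix $d$ outside this set such that
\[I\coloneqq\{x\in X:x\le_Td\}\]
is non-empty. Put $p=(y_0,d)$, so that $X$ is not $p$-coded. Let $\BB=\BB(I,p)$ and $\Omega=\Omega(I,p)$. Fix a countably infinite ordinal $\lambda$ and an $\OD(p)$ surjection $\beta\mapsto b_\beta$ from $\lambda$ onto $\BB^+$.

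\begin{claim}\label{meagre:claim}
There is a countable $\OD(p)$ family $\mathcal K$ of closed nowhere dense subsets of $\Omega$ which is closed under finite unions and covers $\pi^{-1}[X]$.
\end{claim}
\begin{claimproof}
Let $\mathcal K$ consist of the finite unions of sets $\Omega\setminus\bigcup_{b\in D}N_b$, where $D\subseteq\BB^+$ is dense and is $\OD(p,x)$ for some $x\in I$. This family is countable. It is also $\OD(p)$, although its members need not be.

Suppose that $G\notin\bigcup\mathcal K$ and $\pi(G)\in X$, and fix any $x\in I$. Then $G$ is $(p,x)$-generic and $X$ is $(p,x)$-coded. By Lemma \ref{vopenka:lemma}(a) there is $b\in\BB^+$ such that $\pi(G')\in X$ for every $(p,x)$-generic $G'\in N_b$.

For $h\in{}^\omega\lambda$, put $a_0=b$, and let $a_{n+1}$ be $b_{h(n)}$ if $b_{h(n)}\subseteq a_n$ and $a_n$ otherwise. For comeagre many $h$, this sequence meets every $\OD(p,x)$ dense set, and so generates a $(p,x)$-generic ultrafilter $G_h\in N_b$. For such $h$, the real $\pi(G_h)$ is an $\OD(p,h)$ member of $X$. Since $X$ is self-coding, it is $(p,h)$-coded. Lemma \ref{category:lemma}(a) now shows that $X$ is $p$-coded, a contradiction.
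\end{claimproof}

Let $\eta=\lambda^+(p)$, a countable ordinal. By Lemma \ref{stable:lemma}, we can choose a degree $e$ such that, for $q\coloneqq(p,e)$,
\begin{equation}\label{stable:eq}
\text{every $\OD(q)$ subset of $I$ or of $\lambda\times\lambda$ is $\OD(p)$,}
\end{equation}
and such that $e$ computes a well-order of type $\eta$. A surjection from $\lambda$ onto an ordinal is determined by the prewellordering of $\lambda$ which it induces, so $\lambda^+(q)=\eta$. Put
\[Z\coloneqq\{(\hat x,t):x\in I,\ t\in\WO,\ |t|=\eta,\ t\le_Te\}.\]
This is a non-empty countable $\OD(q)$ subset of $\Omega\times\Can$.

Let $\PP$ be the set of triples $r=(F_r,U_r,K_r)$ such that $F_r$ is a non-empty finite subset of $Z$, $U_r$ is a clopen subset of $\Omega\times\Can$ containing $F_r$, and $K_r\in\mathcal K$. Put $r'\le r$ if
\[F_{r'}\supseteq F_r,\qquad U_{r'}\subseteq U_r,\qquad K_{r'}\supseteq K_r,\qquad F_{r'}\cap(K_r\times\Can)\subseteq F_r.\]
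Then $\PP$ is a non-empty countable $\OD(q)$ partial order. Let $\mathcal G$ be the space of sequences $g=\langle r_n:n\in\omega\rangle$ with $r_0\ge r_1\ge\cdots$. It is a closed subspace of ${}^\omega\PP$, where $\PP$ is discrete, so it is Polish. For $g\in\mathcal G$ put
\[C_g\coloneqq\bigcap_nU_{r_n},\qquad P_g\coloneqq\{(\pi(G),t):(G,t)\in C_g\}.\]
Both sets are compact. Let $y_g$ be the join of $y_0$ with the tree of initial segments of members of $P_g$. The map $g\mapsto y_g$ is $\OD(q)$. We show that for comeagre many $g$, the set $P_g$ witnesses that $y_g$ hides a collapse over $X$.

Since $F_{r_0}\subseteq F_{r_n}\subseteq U_{r_n}$ for all $n$, we have $F_{r_0}\subseteq C_g$. Thus for every $g$,
\begin{equation}\label{witness:eq}
P_g\cap(X\times\Can)\text{ contains a pair $(x,t)$ with $t\in\WO$ and $|t|=\eta$.}
\end{equation}

\begin{claim}\label{countable:claim}
For comeagre many $g$, the set $P_g\cap(X\times\Can)$ is countable.
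\end{claim}
\begin{claimproof}
For $K\in\mathcal K$, the set of $g$ such that $K\subseteq K_{r_n}$ for some $n$ is open. It is dense because $(F_r,U_r,K_r\cup K)\le r$ for all $r$.

For $n\in\omega$ and clopen $V\subseteq\Omega\times\Can$, consider the set of $g$ such that
\[F_{r_n}\not\subseteq V\qquad\text{or}\qquad U_{r_m}\cap(K_{r_n}\times\Can)\subseteq V\text{ for some }m.\]
This set is open, and we check that it is dense. Let $r_0\ge\dots\ge r_m$ be given, where $m\ge n$ and $F_{r_n}\subseteq V$. As $r_m\le r_n$, the finite set $F_{r_m}$ lies in the open set $V\cup((\Omega\setminus K_{r_n})\times\Can)$. Choose a clopen subset $U$ of this open set with $F_{r_m}\subseteq U\subseteq U_{r_m}$, and put $r_{m+1}=(F_{r_m},U,K_{r_m})$.

Let $g$ lie in all of these countably many dense open sets. Since $F_{r_n}$ is the intersection of its clopen neighbourhoods, $C_g\cap(K_{r_n}\times\Can)\subseteq F_{r_n}$ for every $n$. Hence $C_g\cap(K\times\Can)$ is finite for every $K\in\mathcal K$. By Claim \ref{meagre:claim}, $C_g\cap(\pi^{-1}[X]\times\Can)$ is countable, and $P_g\cap(X\times\Can)$ is its image.
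\end{claimproof}

It remains to bound $\omega_1(y_g)$. For this we need a chain condition for definable sets of conditions.

\begin{claim}\label{amalgam:claim}
Let $U\subseteq\Omega\times\Can$ be clopen, and let $E$ and $E'$ be non-empty $\OD(q)$ subsets of $\{r\in\PP:U_r=U\}$. Then some $r\in E$ and $r'\in E'$ have a common extension.
\end{claim}
\begin{claimproof}
We first prove the following.
\begin{quote}
$(\dagger)$\ \ If $H\subseteq\PP$ is non-empty and $\OD(q)$, and $K\in\mathcal K$, then there are $b\in\BB$ and $r\in H$ with $N_b\cap K=\emptyset$ and $F_r\subseteq N_b\times\Can$.
\end{quote}
Fix $k$ such that $|F_r|=k$ for some $r\in H$. Let $R_0$ be the set of all $(x_0,\dots,x_{k-1})\in I^k$ such that $F_r=\{(\hat x_i,t_i):i<k\}$ for some $r\in H$ and some reals $t_i$. Then $R_0$ is non-empty and $\OD(q)$. Suppose that $i<k$ and that $R_i\subseteq I^k$ is non-empty and $\OD(q)$. Its projection to coordinate $i$ belongs to $\BB^+$, by \eqref{stable:eq}. As $K$ is nowhere dense, this projection has a subset $a_i\in\BB^+$ with $N_{a_i}\cap K=\emptyset$. Put
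\[R_{i+1}\coloneqq\{(x_0,\dots,x_{k-1})\in R_i:x_i\in a_i\}.\]
This is non-empty, and it is $\OD(q)$ because every element of $\BB$ is. Finally let $b=\bigcup_{i<k}a_i$, and let $r\in H$ be a condition giving rise to some tuple in $R_k$. This proves $(\dagger)$.

Now take any $r^*\in E$. Applying $(\dagger)$ to $E'$ and $K_{r^*}$, we get $b\in\BB$ and $r'\in E'$ with $N_b\cap K_{r^*}=\emptyset$ and $F_{r'}\subseteq N_b\times\Can$. The set
\[E_b\coloneqq\{r\in E:N_b\cap K_r=\emptyset\}\]
is $\OD(q)$ and contains $r^*$. Applying $(\dagger)$ to $E_b$ and $K_{r'}$, we get $r\in E_b$ such that $F_r$ is disjoint from $K_{r'}\times\Can$. Since $r\in E_b$, also $F_{r'}$ is disjoint from $K_r\times\Can$. Therefore $(F_r\cup F_{r'},U,K_r\cup K_{r'})$ extends both $r$ and $r'$.
\end{claimproof}

\begin{claim}\label{omegaone:claim}
For comeagre many $g$ we have $\omega_1(y_g)\le\eta$.
\end{claim}
\begin{claimproof}
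Suppose not. Then for a non-meagre set of $g$ there is an $\OD(y_g)$ surjection $\omega\to\eta$. Let $f_g$ be the least such surjection, whenever there is one, and for $n\in\omega$ and $\beta<\eta$ put
\[Y_{n,\beta}\coloneqq\{g\in\mathcal G:f_g\text{ is defined and }f_g(n)=\beta\}.\]
Say that $r$ \emph{forces} $Y_{n,\beta}$ if $Y_{n,\beta}$ is comeagre among the sequences beginning with $r$.

Deleting the first $m$ terms of $g$ does not change $y_g$. It also maps the sequences beginning with $r_0,\dots,r_m$ homeomorphically onto those beginning with $r_m$. So $Y_{n,\beta}$ is comeagre among the former if and only if $r_m$ forces $Y_{n,\beta}$. It follows that each non-meagre $Y_{n,\beta}$ is forced by some condition, and that if $r$ forces $Y_{n,\beta}$ then so does every extension of $r$. In particular, if $\beta\ne\beta'$, then conditions forcing the disjoint sets $Y_{n,\beta}$ and $Y_{n,\beta'}$ have no common extension.

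There is an $\OD(p)$ surjection from $\lambda$ onto the family of clopen subsets of $\Omega\times\Can$, since these are finite unions of basic rectangles. So for each clopen $U$, the set
\[E(n,U,\beta)\coloneqq\{r\in\PP:U_r=U\text{ and $r$ forces }Y_{n,\beta}\}\]
is $\OD(q)$. By Claim \ref{amalgam:claim}, for each pair $(n,U)$ there is at most one $\beta$ with $E(n,U,\beta)\ne\emptyset$. On the other hand, for each $\beta<\eta$ the set $\bigcup_nY_{n,\beta}$ is non-meagre, so $E(n,U,\beta)\ne\emptyset$ for some $n$ and $U$. The partial map $(n,U)\mapsto\beta$ therefore yields an $\OD(q)$ surjection from $\lambda$ onto $\eta$. This contradicts $\lambda^+(q)=\eta$.
\end{claimproof}

Choose $g$ satisfying Claims \ref{countable:claim} and \ref{omegaone:claim}. By \eqref{witness:eq}, the real $y_1=y_g$ is as required.
\end{proof}

Next we make the property false again, without giving $X$ a code.

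\begin{lemma}\label{off:lemma}
Suppose that $X$ is self-coding and $y_1$ hides a collapse over $X$. Then there is $y_2\ge_Ty_1$ such that $X$ is not $y_2$-coded and $y_2$ does not hide a collapse over $X$.
\end{lemma}
\begin{proof}
Let $P$ be as in Definition \ref{hide:defn}, and let $I$ be the projection of $P\cap(X\times\Can)$ to the first coordinate. Then $I$ is a non-empty countable $\OD(y_1)$ subset of $X$. Fix $x\in I$. Let $\xi$ be a countably infinite ordinal with an $\OD(y_1)$ surjection onto $\BB=\BB(I,y_1)$, and put $\zeta=\xi^+(y_1)$.

\begin{claim}
$\xi^+(y_1,x)=\zeta$.
\end{claim}
\begin{claimproof}
Otherwise there is an $\OD(y_1,x)$ surjection $f:\xi\to\zeta$. Replacing $x$ by a variable in its definition, we obtain an $\OD(y_1)$ family $\langle f_u:u\in I\rangle$ of functions $\xi\to\zeta$ with $f_x=f$. For $b\in\BB^+$ and $i<\xi$, put $F(b,i)=\beta$ if $f_u(i)=\beta$ for all $u\in b$. Whenever $f(i)=\beta$, the set $b=\{u\in I:f_u(i)=\beta\}$ belongs to $\BB^+$ and $F(b,i)=\beta$. So $F$ is an $\OD(y_1)$ partial map from $\BB\times\xi$ onto $\zeta$, contradicting the definition of $\zeta$.
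\end{claimproof}

By Observation \ref{hide:obs}, $X$ is not $y_1$-coded. By Lemma \ref{category:lemma} we can therefore choose a surjection $h:\omega\to\xi$ such that $X$ is not $(y_1,h)$-coded and
\[\omega_1(y_1,h)=\zeta=\omega_1(y_1,x,h).\]
Let $y_2$ be the join of $y_1$ with $\{(m,n):h(m)\le h(n)\}$. Then $\OD(y_2)=\OD(y_1,h)$. So $X$ is not $y_2$-coded, and $\omega_1(y_2)=\omega_1(y_2,x)$.

Let $P'$ be a closed set given by a tree recursive in $y_2$, and suppose that $J=P'\cap(X\times\Can)$ is countable. As $X$ is $x$-coded, $J$ is $(y_2,x)$-coded. By Corollary \ref{countable:cor}, all its members are $\OD(y_2,x)$. So if $(u,t)\in J$ and $t\in\WO$, then $|t|<\omega_1(y_2,x)=\omega_1(y_2)$. Hence $y_2$ does not hide a collapse over $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{selfcoding:prop}]
Suppose that there is no such $y$. Self-coding sets are $\OD$, so for each real $y$ we may let $X(y)$ be the first self-coding set, in the canonical well-order of $\OD$, which is not $y$-coded. This depends only on the degree of $y$. Moreover,
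\begin{equation}\label{same:eq}
\text{if $y\le_Ty'$ and $X(y)$ is not $y'$-coded, then $X(y')=X(y)$,}
\end{equation}
since every $y$-coded set is $y'$-coded. Consider the Turing-invariant set
\[H\coloneqq\{y:y\text{ hides a collapse over }X(y)\}.\]

Let $y_0$ be any real, and put $X=X(y_0)$. Take $y_1\ge_Ty_0$ from Lemma \ref{on:lemma}, and then $y_2\ge_Ty_1$ from Lemma \ref{off:lemma}. The set $X$ is neither $y_1$-coded nor $y_2$-coded, so $X(y_1)=X(y_2)=X$ by \eqref{same:eq}. Hence $y_1\in H$ and $y_2\notin H$. So both $H$ and its complement meet every cone, contradicting Fact \ref{ad:fact}(c).

For the last statement, fix $y$ as in the first. Any family of self-coding sets is well-orderable, and we may assign to each member its least $\OD(y)$ code. Now apply Observation \ref{closure:obs}(b).
\end{proof}

\section{Every set of reals is $\infty$-Borel}\label{wadge:section}
In this section we work with subsets of $\Bai$ and of its finite powers, and $\neg A$ denotes the complement of $A$. Recall that $A\le_WB$ if $A=f^{-1}[B]$ for some continuous $f$. For a pointclass $\Gamma$, let $\Gd=\{\neg A:A\in\Gamma\}$. We say that $\Gamma$ has the \emph{separation property} if for all disjoint $B_0,B_1\in\Gamma$ there is a set in $\Gamma\cap\Gd$ which contains $B_0$ and is disjoint from $B_1$. We use the following classical consequences of $\DC+\AD$. Parts (a)--(c) can be found in \cite{vanwesepwadge}.

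\begin{fact}\label{wadge:fact}\leavevmode
\begin{enumerate}[(a)]
\item \textup{(Wadge)} For all $A,B$, either $A\le_WB$ or $B\le_W\neg A$.
\item \textup{(Martin, Monk)} There is an ordinal rank $A\mapsto|A|_W$ such that $|A|_W\le|B|_W$ if and only if $A\le_WB$ or $A\le_W\neg B$.
\item \textup{(Steel, Van Wesep)} If $A\le_W\neg A$, then every $x\in\Bai$ has an initial segment $s$ such that $\{u:s^\frown u\in A\}$ has smaller rank than $A$.
\item \textup{(Steel \cite{steelsep}, Van Wesep \cite{vanwesepsep})} If $A\not\le_W\neg A$ and $\Gamma=\{B:B\le_WA\}$, then exactly one of $\Gamma$ and $\Gd$ has the separation property.
\end{enumerate}
\end{fact}

Claims \ref{exists:claim} and \ref{reduction:claim} below are standard arguments from the theory of pointclasses \cite{kss,steelclosure,vanwesepsep}. The rank which we then define is modelled on the prewellordering arguments of Kechris, Solovay and Steel \cite{kss}.

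\begin{proof}[Proof of Theorem \ref{borel:thm}]
Let $\Delta$ be the class of $\infty$-Borel sets. By Observation \ref{closure:obs} and Corollary \ref{projection:cor}, $\Delta$ is closed under continuous preimages and countable unions, and it contains every set which is projectively definable from finitely many of its members.

Suppose that there is a set outside $\Delta$, and let $A$ be one of least rank. Then $\Delta$ consists exactly of the sets of rank less than $|A|_W$. If $A\le_W\neg A$, then Fact \ref{wadge:fact}(c) writes $A$ as a countable union of sets in $\Delta$. So $A\not\le_W\neg A$. Putting $\Gamma=\{B:B\le_WA\}$, we have $\Gamma\cap\Gd=\Delta$.

Replacing $A$ by $\neg A$ if necessary, we may assume that $\Gd$ has the separation property and $\Gamma$ does not. Fix disjoint $U_0,U_1\in\Gamma$ which cannot be separated by a set in $\Delta$. By Fact \ref{wadge:fact}(a),
\begin{equation}\label{wadge:eq}
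\text{if $B\notin\Gd$, then $A\le_WB$.}
\end{equation}

\begin{claim}\label{exists:claim}
$\Gd$ is closed under projections and finite unions. Hence $\Gamma$ is closed under finite intersections.
\end{claim}
\begin{claimproof}
Suppose that the projection of some set in $\Gd$ is not in $\Gd$. By \eqref{wadge:eq}, every set in $\Gamma$ is then a projection of a set in $\Gd$. Let $U_i$ be the projection of $B_i\in\Gd$. The sets
\[\{(x,u,v):(x,u)\in B_0\}\qquad\text{and}\qquad\{(x,u,v):(x,v)\in B_1\}\]
are disjoint members of $\Gd$, so some $D\in\Delta$ contains the first and misses the second. Then $\{x:\exists u\,\forall v\ (x,u,v)\in D\}$ is in $\Delta$ and separates $U_0$ from $U_1$, a contradiction.

If $B_0,B_1\in\Gd$, then $\{(x,u):u(0)<2\text{ and }x\in B_{u(0)}\}$ is in $\Gd$, as we can define a reduction to $\neg A$ separately for each value of $u(0)$. Its projection is $B_0\cup B_1$.
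\end{claimproof}

\begin{claim}\label{reduction:claim}
For $B_0,B_1\in\Gamma$ there are disjoint $B_0',B_1'\in\Gamma$ with $B_i'\subseteq B_i$ and $B_0'\cup B_1'=B_0\cup B_1$.
\end{claim}
\begin{claimproof}
Let player I produce $a\in\Bai$ and player II produce $b\in\Bai$. Player II wins if $a\notin B_0\cup B_1$, or if $a\in B_i$ and $b\in U_i$ for some $i<2$. A winning strategy for I would give a continuous $f$ such that the sets $\neg f^{-1}[B_i]\in\Gd$ are disjoint and $U_i\subseteq\neg f^{-1}[B_i]$. Separating these sets would separate $U_0$ from $U_1$. So II has a winning strategy. If $f$ is the continuous map which it induces, put $B_i'=B_i\cap f^{-1}[U_i]$.
\end{claimproof}

\begin{claim}\label{intersection:claim}
If $B\in\Gd$ and $D\in\Delta$, then $B\cap D\in\Gd$.
\end{claim}
\begin{claimproof}
If not, then by \eqref{wadge:eq} we can write $A=B'\cap D'$ with $B'\in\Gd$ and $D'\in\Delta$. Let $K\subseteq D'$ be non-empty and analytic, say $K=f[\Bai]$ with $f$ continuous. Then $f^{-1}[A]=f^{-1}[B']$ belongs to $\Gamma\cap\Gd=\Delta$. So its image $A\cap K$ belongs to $\Delta$. Proposition \ref{gluing:prop} now gives $A\in\Delta$, a contradiction.
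\end{claimproof}

By Claim \ref{reduction:claim}, there are disjoint $P,Q\in\Gamma$ with
\[P\subseteq\Bai\times A,\qquad Q\subseteq A\times\Bai,\qquad P\cup Q=(\Bai\times A)\cup(A\times\Bai).\]
Thus $P_x\subseteq A$ for every $x$, and $P_x=A$ when $x\notin A$. For $Z\subseteq A$ write
\[P^Z\coloneqq P\cap(Z\times\Bai)=(Z\times\Bai)\setminus Q.\]
If $Z\in\Delta$, then $P^Z\in\Gamma$ by Claim \ref{exists:claim} and $P^Z\in\Gd$ by Claim \ref{intersection:claim}, so $P^Z\in\Delta$. We divide $A$ into pieces according to the ranks of the sections of $P$. That is, we consider the equivalence relation
\[R\coloneqq\{(w,u)\in A\times A:|P_w|_W=|P_u|_W\}.\]

\begin{claim}\label{rank:claim}
If $K\subseteq A$ is analytic, then $R\cap(K\times\Bai)\in\Delta$.
\end{claim}
\begin{claimproof}
We have $P^K\in\Delta$. Diagonalising against all continuous preimages of $P^K$ and of its complement gives a set $D$, projectively definable from $P^K$, with $|D|_W>|P^K|_W$. In particular $D\in\Delta$, and $|P_w|_W<|D|_W$ for all $w\in K$. Fix a continuous $f$ with $D=f^{-1}[A]$, and let
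\[E\coloneqq\{x:\exists v\ (v\in D\text{ and }(x,f(v))\notin P)\}.\]
By Claims \ref{exists:claim} and \ref{intersection:claim}, $E\in\Gd$. If $x\notin A$ then $f[D]\subseteq A=P_x$, so $x\notin E$. Thus $E$ and $\neg A$ are disjoint sets in $\Gd$, and there is $Z\in\Delta$ with $E\subseteq Z\subseteq A$.

If $x\notin E$, then $f[D]\subseteq P_x\subseteq A$. In that case $D=f^{-1}[P_x]$, and so $|P_x|_W\ge|D|_W$. Hence $Z$ contains every $x$ with $|P_x|_W<|D|_W$. In particular it contains $K$, and every point which is $R$-equivalent to a point of $K$. Therefore
\[R\cap(K\times\Bai)=\{(w,u)\in K\times Z:|(P^Z)_w|_W=|(P^Z)_u|_W\}.\]
By Fact \ref{wadge:fact}(b), equality of ranks can be expressed by quantifying over continuous functions and reals. So this set is projectively definable from $K$, $Z$ and $P^Z$, which all belong to $\Delta$.
\end{claimproof}

By Claim \ref{rank:claim} and Lemma \ref{uniform:lemma}, there is a real $z$ such that $R_w$ is $(z,w)$-coded for every $w\in A$. Increasing $z$, we may assume that $A$ and $P$ are $\OD(z)$. Each $R$-class has the form $\{u\in A:|P_u|_W=\alpha\}$ for an ordinal $\alpha$, so it is $\OD(z)$.

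Hypothesis \eqref{star} remains true if we replace $A_0$ by the pair $(A_0,z)$. After this replacement, every $R$-class is self-coding. By Proposition \ref{selfcoding:prop}, their union $A$ is $\infty$-Borel. This contradiction completes the proof.
\end{proof}

\section{Partition relations}\label{partition:section}
We now drop \eqref{star} and work in $\ZF+\DCR+\AD$. The passage from codes to homogeneous sets is not new. The following argument is Schilhan's extension of Mathias's proof for Solovay's model, in the form for $\infty$-Borel colourings pointed out by Chan; see \cite[\S4]{gardiner}.

We use three facts about Mathias forcing over an inner model $M$ of \s{ZFC} \cite{mathias}. Any sentence can be decided by shrinking a condition $\langle s,a\rangle$ without changing the stem $s$. Every infinite subset of a Mathias real over $M$ is a Mathias real over $M$. Finally, the forcing preserves $\omega_1^M$.

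\begin{prop}\label{polarised:prop}
For every $F:[\omega]^\omega\times[0,\infty)\to2$ there are $H_0\in[\omega]^\omega$ and $H_1\subseteq[0,\infty)$ such that $H_1$ is order-isomorphic to $\Q$ and $F$ is constant on $[H_0]^\omega\times H_1$.
\end{prop}
\begin{proof}
By Theorem \ref{borel:thm}, the set $F^{-1}[\{1\}]$ has a code $c$. Let $M=L[c]$. Fact \ref{ad:fact}(b) needs only \AD, and two applications of it show that $M$ contains only countably many sets of reals. So there is a Mathias real $r$ over $M$.

Let $z\in[0,\infty)\cap M$. Say that $a\in[\omega]^\omega\cap M$ \emph{gives $z$ colour $1$} if, in $M$, the condition $\langle\emptyset,a\rangle$ forces $(\dot r,\check z)\in B_c$. Say that it \emph{gives $z$ colour $0$} if this condition forces the negation. The conditions $\langle s,a\rangle$ such that $a$ gives $z$ a colour are dense. So $z$ lies in one of the sets
\[Z_{n,i}\coloneqq\{z\in[0,\infty)\cap M:\text{some $a\in M$ with $r\setminus n\subseteq a$ gives $z$ colour }i\}.\]
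If $z\in Z_{n,i}$, as witnessed by $a$, then every $x\in[r\setminus n]^\omega$ is a Mathias real over $M$ whose filter contains $\langle\emptyset,a\rangle$. Hence $F(x,z)=i$.

The family $\langle Z_{n,i}:n\in\omega,\,i<2\rangle$ belongs to $M[r]$, and its union is uncountable there. So some $Z_{n,i}$ is uncountable in $M[r]$, and therefore contains a copy $H_1$ of $\Q$. Put $H_0=r\setminus n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ramsey:thm}]
Applying Proposition \ref{polarised:prop} to colourings which ignore the second coordinate gives $\omega\rightarrow(\omega)^\omega$.

For the real line we use the following results of Gardiner \cite[Theorem 2 and \S4]{gardiner}, which hold in \ZF\ with Countable Choice for sets of reals. If every set of reals has the perfect set property, then no relation $\Rr\rightarrow(\sigma)^\tau$ with $\tau$ uncountable holds. If $\tau$ is countably infinite, then the relation fails unless $(\sigma,\tau)$ or $(\sigma^*,\tau^*)$ is as in (a), (b) or (c). The relations in (a) and (b) are equivalent to $\omega\rightarrow(\omega)^\omega$. Since \AD\ implies the perfect set property, and $\Rr$ is isomorphic to its reverse, it only remains to prove the relations in (c).

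Let $\psi$ be as in (c), and let $G:[\R]^{\omega+1}\to2$. Fix a set $L$ of negative real numbers of type $\omega$, and colour $[L]^\omega\times[0,\infty)$ by $F(x,z)=G(x\cup\{z\})$. Since $\psi$ embeds in $\Q$, Proposition \ref{polarised:prop} gives $H_0\in[L]^\omega$ and $H_1\subseteq[0,\infty)$ of type $\psi$ such that $F$ is constant on $[H_0]^\omega\times H_1$. As $\omega+1\not\le\psi$, a copy of $\omega+1$ in $H_0\cup H_1$ must have its first $\omega$ points in $H_0$ and its last point in $H_1$. So $H_0\cup H_1$ is homogeneous for $G$, and it has type $\omega+\psi$.
\end{proof}

We record three further consequences. Part (a) answers \cite[Problem 4.1]{tornquist} over $\ZF+\DCR$.

\begin{cor}\label{further:cor}
$(\ZF+\DCR+\AD)$
\begin{enumerate}[(a)]
\item There is no infinite maximal almost disjoint family of subsets of $\omega$.
\item Every relation on the reals with countable sections can be uniformised.
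\item $\AD^+$ holds if and only if ordinal determinacy holds.
\end{enumerate}
\end{cor}
\begin{proof}
He, Luo and Zhang \cite[Theorem 1.1]{heluozhang} derive (a) from $\omega\rightarrow(\omega)^\omega$ and Countable Choice for sets of reals. For (b), let $R$ be such a relation and work in $L(R,\R)$, where \eqref{star} holds. There $R$ is $z$-coded for some real $z$. By Corollary \ref{countable:cor}, every member of $R_x$ is $\OD(z,x)$, so we may select the least one. Part (c) is immediate from Theorem \ref{borel:thm} and the definition of $\AD^+$.
\end{proof}

\section{Further work}
Dependent Choice enters our proof in two essential places: the well-foundedness of the ultraproducts in Lemma \ref{cone:lemma}, and the choice of a counterexample of least Wadge rank. It is not known whether \AD\ implies \DCR, and one can ask for less.

\begin{q}
Is $\omega\rightarrow(\omega)^\omega$ provable in $\ZF+\AD$ without \DCR?
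\end{q}

By Corollary \ref{further:cor}(c), the following is what remains of the problem of deriving $\AD^+$ from $\AD+\DCR$.

\begin{q}
Does $\ZF+\DCR+\AD$ imply ordinal determinacy?
\end{q}

\end{document}
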